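\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\der}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\aabs}[1]{\lVert #1 \rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\II}{\mathrm{II}}
\newcommand{\curv}{\mathcal R}
\newcommand{\free}{\mathcal V}
\newcommand{\sing}{\mathcal S}
\newcommand{\vg}{\nabla^{\mathsf v}}
\newcommand{\hg}{\nabla^{\mathsf h}}

\title[Broken ray transform with several obstacles]{Broken ray transform with any number of convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

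\begin{document}

\begin{abstract}
We prove that the broken ray transform determines tensor fields of all orders, up to the natural gauge, in a compact domain of a Cartan--Hadamard manifold containing any finite number of strictly convex reflecting obstacles. Trapped rays and repeated tangencies are allowed, and the accessible boundary need not be convex. For functions and one-forms no curvature condition is needed: it suffices that broken rays have no conjugate points, at finite distance or at infinity. The main step is to show that every measurable solution of the transport equation is Lipschitz. We also treat the periodic broken ray transform.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Basic setup}
Suppose that a domain contains reflecting obstacles, and that we know the integrals of a function over the billiard trajectories that join two points of the outer boundary. We ask whether these integrals determine the function. The question arises in inverse boundary value problems with partial data~\cite{Eskin,KS}, and the use of energy identities for it goes back to Mukhometov~\cite{Mukhometov}.

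Ilmavirta and Salo~\cite{IS} proved uniqueness for $C^2$ functions on nonpositively curved surfaces with strictly convex outer boundary. They assumed that broken rays have bounded length and that each has at most one nearly tangential reflection. Under assumptions of the same kind, Ilmavirta and Paternain~\cite{IP} covered all dimensions and tensor orders, and Jathar, Kar and Railo~\cite{JKR} covered twisted geodesics. These are results for one obstacle, since the shortest segment between two convex obstacles is a trapped ray. Eskin~\cite{Eskin} allowed several obstacles in the plane, but they must have corners that prevent trapping.

The case of two smooth convex obstacles in the Euclidean plane, at least one of them strictly convex, is posed as an open problem in~\cite{Thesis} and in the survey~\cite{JR}. The survey also asks for a theorem without curvature assumptions, and suggests studying the broken index form. We solve the first problem, for any number of obstacles and in any dimension. We also remove the curvature assumption when there are no conjugate points along broken rays.

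\subsection{Main result}
Let $(M,g)$ be a smooth, compact, connected Riemannian manifold of dimension $n\geq2$ with smooth boundary and interior $M^\circ$. Let $\nu$ be the outer unit normal and $\II(\xi,\eta)=\ip{\nabla_\xi\nu}{\eta}$ the second fundamental form. Thus $\II\leq0$ on the boundary of a convex obstacle, and we call the obstacle strictly convex if $\II<0$. The reflecting set $R\subset\partial M$ is a compact domain in $\partial M$, not necessarily connected, with smooth and possibly empty boundary $\Sigma$. The accessible set is $E=\partial M\setminus R$. We write $\rho\xi=\xi-2\ip{\xi}{\nu}\nu$.

A \emph{broken ray} is a unit speed curve $\gamma\colon I\to M$, where $I\subset\R$ is a closed interval of positive and possibly infinite length, that is geodesic apart from a locally finite set of reflection times $t_k$ interior to $I$. At these times $\gamma(t_k)\in R$ and $\dot\gamma(t_k+)=\rho\dot\gamma(t_k-)$. A ray may touch $\partial M$ tangentially. Such a contact is not a reflection, except that a contact with $R$ at which $\II(\dot\gamma,\dot\gamma)=0$ may be declared to be one. This exception never arises for strictly convex obstacles. A ray is \emph{regular} if it meets $\partial M$ only transversally and avoids $\Sigma$.

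We write normal vector fields along $\gamma$ in an orthonormal frame of $\dot\gamma^\perp$ that is parallel between reflections and is mapped by $\rho$ at each of them. Let $\curv$ be the curvature operator on $\dot\gamma^\perp$. A \emph{Jacobi field} is a continuous function $J\colon I\to\R^{n-1}$ with
\begin{equation}\label{eq:jacobi}
\ddot J+\curv J=0\ \text{ for }t\neq t_k,\qquad \dot J(t_k+)-\dot J(t_k-)=B_kJ(t_k).
\end{equation}
At a transversal reflection with $v=\dot\gamma(t_k-)$ the symmetric matrix $B_k$ is given by
\begin{equation}\label{eq:B}
\ip{B_k\xi}{\xi}=-\frac{2\,\II(W_v\xi,W_v\xi)}{\abs{\ip v\nu}},\qquad W_v\xi=\ip v\nu\xi-\ip\xi\nu v.
\end{equation}
This is the reflection law of \cite[Section 5.1]{IS} for normal fields. At a tangential reflection we put $B_k=0$. Our hypotheses are the following.
\begin{itemize}
\item[(C)] $\II\leq0$ in a neighbourhood of $R$ in $\partial M$.
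\item[(J)] No broken ray $\gamma\colon I\to M$ carries a nonzero bounded Jacobi field that vanishes on $\partial I$.
\end{itemize}
For compact $I$, condition (J) says that there are no conjugate points. For $I=\R$ it is the analogue of Eberlein's criterion for hyperbolicity~\cite{Eberlein}.

We identify a symmetric tensor field $f$ with the function $f_x(v,\dots,v)$ on the unit sphere bundle $SM$, and denote the symmetrized covariant derivative by $\der^s$.

\begin{theorem}\label{thm:main}
Assume \textup{(C)}, \textup{(J)} and $E\neq\emptyset$. Let $f$ be a $C^1$ symmetric tensor field of order $m\geq0$. If $m\geq2$, assume also that the sectional curvature is nonpositive. Then $f$ integrates to zero over all regular broken rays with both endpoints on $E$ if and only if
\[
f=\der^sh,\qquad h=0\text{ over }E,\qquad h\circ\rho=h\text{ over }R
\]
for a Lipschitz symmetric tensor field $h$ of order $m-1$. For $m=0$ this means that $f=0$. If $f$ is smooth, so is $h$.
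\end{theorem}

In nonpositive curvature (J) is easy to verify.

\begin{proposition}\label{prop:examples}
Assume \textup{(C)} and that the sectional curvature is nonpositive. Then \textup{(J)} holds in each of the following cases:
\begin{enumerate}
\item[(a)] no broken ray is defined on all of $\R$;
\item[(b)] the sectional curvature is negative;
\item[(c)] $\II<0$ on $R$ and no unbroken geodesic in $M$ is defined on all of $\R$;
\item[(d)] $M=\widehat M\setminus(O_1\cup\dots\cup O_N)$ and $R=\bigcup_j\partial O_j$, where $\widehat M$ is a compact smooth domain in a Cartan--Hadamard manifold, the $O_j$ are smooth convex open sets with disjoint closures in its interior, and all but at most one of them are strictly convex.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:jacobi}, a Jacobi field satisfies
\[
\tfrac12\partial_t^2\abs J^2=\abs{\dot J}^2-\ip{\curv J}{J}+\sum_k\ip{B_kJ}{J}\delta_{t_k},
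\]
and every term on the right is nonnegative. If $J$ violates (J), then $\abs J^2$ is a nonzero bounded convex function vanishing on $\partial I$. Hence $I=\R$, $\abs J$ is a positive constant, and all the terms vanish. This settles (a) and (b). It also shows that the ray has no transversal reflection at a point where $\II<0$, because $B_k>0$ there. This settles (c). In case (d) the ray can reflect transversally on only one obstacle, and a geodesic that leaves a convex set never returns to it. The ray would therefore contain a geodesic half-line, which cannot stay in $\widehat M$.
\end{proof}

\begin{remark}
The geometries of \cite[Theorem 1]{IS} and of the main theorem of~\cite{IP} have a concave reflecting boundary and rays of bounded length, so they fall under (a). Case (d) contains the two-obstacle problem of~\cite{Thesis,JR}. It puts no condition, such as absence of eclipses, on the positions of the obstacles.
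\end{remark}

\begin{remark}
Condition (J) cannot be omitted. Injectivity fails for two convex planar obstacles with parallel flat sides facing each other \cite[Figure 2]{IS}, and there the rays bouncing between the sides carry constant Jacobi fields. We do not claim that (J) is necessary, and we do not prove a stability estimate.
\end{remark}

Without reflections, hyperbolic trapping was treated by Guillarmou~\cite{Guillarmou}, and for nonconvex boundaries by Guillarmou, Mazzucchelli and Tzou~\cite{GMT}. Their regularity theory is microlocal and needs a smooth flow. We start instead from Hopf's argument~\cite{Hopf}, together with estimates for the size and distortion of wave fronts of the kind used by Sinai and Chernov~\cite{Sinai,SC}. These show that the solution of the transport equation, composed with a bounded function, has bounded variation. The new point is that the singular part of its derivative would produce a Jacobi field forbidden by (J). No description of the trapped set or of multiple tangencies is required.

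Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:outline} reduces Theorem~\ref{thm:main} to an energy lemma and a regularity lemma, which are proved in Sections~\ref{sec:pestov} and~\ref{sec:reg}. Section~\ref{sec:appl} deals with periodic rays and the length spectrum of Sinai billiards.

\section{Preliminaries}\label{sec:prelim}

From now on we assume (C) and (J), and we allow $E=\emptyset$. We embed $M$ in a closed manifold of the same dimension, with geodesic flow $g_t$ and geodesic vector field $X$. Let $r$ be a smooth function that is positive in $M^\circ$ and equals the signed distance to $\partial M$ near $\partial M$.

There is $\ell_0>0$ such that \emph{a geodesic leaving $R$ transversally does not meet $\partial M$ again within time $\ell_0$}. Indeed, (C) gives $\nabla^2r\geq-Cr\,g$ in $M$ near $R$. Along such a geodesic $\ddot r+Cr\geq0$, and so $r(t)\geq\dot r(0)\sin(\sqrt Ct)/\sqrt C$ for a uniform time. We will decrease $\ell_0$ when convenient.

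For $z\in SM^\circ$ let $\gamma_z$ be the ray with $\dot\gamma_z(0)=z$, continued in both directions through transversal reflections on $R\setminus\Sigma$ and stopped at the first other contact with $\partial M$. Its time interval has ends $-\tau_-(z)$ and $\tau_+(z)$, which may be infinite. A finite end is either an \emph{exit}, meaning a transversal arrival at $E$, or it is \emph{singular}, meaning that the velocity lies in one of the $(2n-3)$-dimensional manifolds
\[
\sing_1=S(\partial M),\qquad \sing_2=SM|_\Sigma.
\]
Put $\phi_tz=\dot\gamma_z(t)$. On the open set where $z$ and $\phi_tz$ both lie in $SM^\circ$, the map $\phi_t$ is a diffeomorphism onto its image and preserves $X$ and the Liouville measure $\mu$. Tangent vectors of $SM$ orthogonal to $X$ are identified with Cauchy data $(J,\dot J)$, and $\der\phi_t$ acts on them by solving \eqref{eq:jacobi}; see \cite[Section 5.1]{IS}. We write $\aabs{J(t)}=\abs{J(t)}+\abs{\dot J(t)}$. Almost no $z$ has a singular end, since the maps
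\begin{equation}\label{eq:Psi}
\Psi_i(\zeta,s)=g_{-s}\zeta,\qquad(\zeta,s)\in\sing_i\times\R,
\end{equation}
have null images.

The index form of a broken ray is
\[
Q(Y)=\int(\abs{\dot Y}^2-\ip{\curv Y}{Y})\,\der t+\sum_k\ip{B_kY(t_k)}{Y(t_k)}.
\]
By (C) we have $B_k\geq0$. We denote the associated bilinear form by $Q(Y,Z)$. A field $Y\in H^1_{\mathrm{loc}}$ is a Jacobi field if and only if $Q(Y,Z)=0$ for all $Z\in H^1$ with compact support in the interior of $I$. For a scalar Lipschitz function $\chi$ with compact support,
\begin{equation}\label{eq:ims}
Q(\chi Y)=Q(Y,\chi^2Y)+\int\dot\chi^2\abs Y^2\,\der t.
\end{equation}

For the calculus on $SM$ we follow \cite{PSU,IP}. The vertical and horizontal gradients $\vg u$ and $\hg u$ take values in $v^\perp$. The vertical Laplacian $\Delta=-\operatorname{div}^{\mathsf v}\vg$ has eigenvalue $k(k+n-2)$ on functions of degree $k$, and $u=\sum_ku_k$ is the corresponding expansion. One has $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$, and
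\begin{equation}\label{eq:comm}
[X,\vg]=-\hg,\qquad[X,\Delta]=2\operatorname{div}^{\mathsf v}\hg+(n-1)X.
\end{equation}
Tensor fields of order $m$ are the sums of functions of degrees $m,m-2,\dots$, and $\der^s$ acts on them as $X$.

\section{Outline of proof of Theorem~\ref{thm:main}}\label{sec:outline}

Let $\mathcal A$ be the space of real Lipschitz functions $u$ on $SM$ with $u=0$ over $E$ and $u\circ\rho=u$ over $R$. The Pestov identity gives the following.

\begin{lemma}\label{lma:pestov}
Let $f$ be a $C^1$ symmetric tensor field of order $m$, and assume that $m\leq1$ or that the sectional curvature is nonpositive. If $Xu=-f$ for some $u\in\mathcal A$, then $f=\der^sh$ for a tensor field $h\in\mathcal A$ of order $m-1$. If $f$ is smooth, so is $h$.
\end{lemma}

Let $f\in C^1(SM)$ be real and put $F_t(z)=\int_0^tf(\phi_sz)\,\der s$. A measurable function $u\colon SM^\circ\to\R$ is a \emph{measurable solution} for $f$ if there is a flow invariant set $\Omega\subset SM^\circ$ of full measure such that for all $z\in\Omega$
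\begin{equation}\label{eq:cocycle}
u(z)-u(\phi_tz)=F_t(z)\quad\text{whenever }\phi_tz\in SM^\circ,
\end{equation}
and $u(\phi_tz)\to0$ at each exit of $\gamma_z$, forward or backward. No integrability is assumed. The next lemma is the heart of the paper.

\begin{lemma}\label{lma:reg}
Every measurable solution for $f\in C^1(SM)$ agrees almost everywhere with a function $u\in\mathcal A$. It satisfies $Xu=-f$ and $\aabs{\der u}_{L^\infty}\leq C\aabs f_{C^1}$, where $C$ depends only on $(M,g,R)$.
\end{lemma}

\begin{corollary}\label{cor:ergodic}
If $E\neq\emptyset$, then almost every ray exits in both directions. If $E=\emptyset$, then $\phi_t$ is ergodic.
\end{corollary}

\begin{proof}
By Lemma~\ref{lma:reg}, measurable solutions for $f=0$ are constant almost everywhere. For $E=\emptyset$ this is ergodicity. For $E\neq\emptyset$ the indicator function of $\{\tau_+=\tau_-=\infty\}$ is such a solution and vanishes on a nonempty open set, hence almost everywhere. The sets $\{\tau_+=\infty,\ k<\tau_-\leq k+1\}$ with $k=0,1,\dots$ are disjoint and have equal measure, so they are null. The same holds with time reversed.
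\end{proof}

Ergodicity of dispersing billiards is due to Sinai~\cite{Sinai} in the plane; for flat tori of higher dimension see \cite{SC,BCST,Batchourine}. We do not use these results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the integrals of $f$ vanish. By Corollary~\ref{cor:ergodic}, the function $u(z)=F_{\tau_+(z)}(z)$ is defined almost everywhere. It satisfies \eqref{eq:cocycle} and tends to zero at the forward exit. It tends to zero at the backward exit by the hypothesis on $f$. Lemmas~\ref{lma:reg} and~\ref{lma:pestov} now give $h$.

Conversely, if $f=Xh$ with $h\in\mathcal A$, then $F_t=h\circ\phi_t-h$ along almost every ray, and by continuity along every regular one.
\end{proof}

\section{Proof of Lemma~\ref{lma:pestov}}\label{sec:pestov}

In this section norms and inner products are those of $L^2(SM)$. We use the Pestov identity with reflecting boundary, proved in \cite{IP} and for surfaces in \cite{IS}. It states that on any compact manifold with boundary, if $u\in C^\infty(SM)$ satisfies $u\circ\rho=u$ over $\partial M$, then $Z=\vg u$ satisfies
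\begin{equation}\label{eq:pestov}
\begin{split}
&\aabs{\vg Xu}^2-(n-1)\aabs{Xu}^2\\
&\qquad=\aabs{XZ}^2-(\curv Z,Z)-\int_{\partial(SM)}\II(W_vZ,W_vZ).
\end{split}
\end{equation}

We need two facts about $u\in\mathcal A$. First, each $u_k$ lies in $\mathcal A$ and
\begin{equation}\label{eq:summable}
\sum_k\aabs{X_+u_k}^2<\infty.
\end{equation}
This holds because the projections $u\mapsto u_k$ commute with $\rho$ and with parallel transport, and $\aabs{X_+u_k}\leq\aabs{Xu_k}$ is at most the norm of the full covariant derivative of $u_k$ in $x$.

Second, $u_k$ is an $H^1$ limit of smooth elements of $\mathcal A$ of degree $k$. To see this, extend $\rho$ to a collar of $\partial M$ using $\nu=-\nabla r$, and split the bundle of spherical harmonics of degree $k$ there into its even and odd subbundles. The odd part of $u_k$ vanishes on $\partial M$ and the even part vanishes on $\overline E$. Cut each part off within distance $\eps$ of the respective set. Since the parts are Lipschitz, the error tends to zero in $H^1$. Then mollify within each subbundle.

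\subsection*{Orders $m\leq1$}
Let first $u\in\mathcal A$ be smooth. Along a regular ray, $Y(t)=Z(\phi_tz)$ is continuous in the reflected frame and vanishes at exits. Lemma~\ref{lma:coercive} below gives $Q(Y)\geq\eps_0\int\abs Y^2$ for fields vanishing at both ends. Reflections are distributed according to the density $\ip v\nu$ on the half of $\partial(SM)$ where $\ip v\nu>0$.

If $E\neq\emptyset$, then Corollary~\ref{cor:ergodic}, Santal\'o's formula and \eqref{eq:B} show that the right side of \eqref{eq:pestov} is the integral of $Q(Y)$ over all rays. Hence
\begin{equation}\label{eq:pestov-ineq}
\aabs{\vg Xu}^2-(n-1)\aabs{Xu}^2\geq\eps_0\aabs{\vg u}^2.
\end{equation}
If $E=\emptyset$, apply the same bound to $\chi(t/L)Y(t)$ with $0\neq\chi\in C_c^\infty(\R)$, integrate over $z\in SM$, divide by $L$ and let $L\to\infty$. This gives \eqref{eq:pestov-ineq} again. By approximation, \eqref{eq:pestov-ineq} holds for all $u\in\mathcal A$ of finite degree.

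Now let $u$ be as in the lemma. Take $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[0,1]$ and put $u^N=\sum_k\chi(k/N)u_k$. The equation $Xu=-f$ gives
\begin{equation}\label{eq:recursion}
X_+u_k+X_-u_{k+2}=0\qquad(k\geq m).
\end{equation}
Therefore, for large $N$,
\[
Xu^N+f=\sum_{N-2\leq k\leq2N}\bigl(\chi(\tfrac kN)-\chi(\tfrac{k+2}N)\bigr)X_+u_k.
\]
The coefficients are $O(1/N)$ and the degrees are $O(N)$. By \eqref{eq:summable}, this function and its vertical gradient tend to zero in $L^2$. Thus \eqref{eq:pestov-ineq} holds for $u$. If $m=0$, it gives $f=0$. If $m=1$, its left side vanishes, so $u$ depends only on $x$ and we take $h=-u$.

\subsection*{Nonpositive curvature}
Here we follow the argument of \cite{GK,PSU,IP}. For smooth $u_k\in\mathcal A$, the identities \eqref{eq:pestov} and \eqref{eq:comm} give $\aabs{\hg u_k}^2+(Xu_k,[X,\Delta]u_k)\leq0$, that is,
\begin{equation}\label{eq:beurling}
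\aabs{\hg u_k}^2+(2k+n-3)\aabs{X_-u_k}^2\leq(2k+n-1)\aabs{X_+u_k}^2.
\end{equation}
By approximation this holds for the components of our $u$. Together with \eqref{eq:recursion} it shows that for $k\geq m$ the quantity $(2k+n+1)\aabs{X_+u_k}^2$ does not decrease when $k$ is replaced by $k+2$. In view of \eqref{eq:summable}, $X_+u_k=0$ for $k\geq m$. Then $X_-u_k=0$ for $k\geq m$ by \eqref{eq:beurling}, the case $k=0$ being trivial. Hence $X\sum_{k<m}u_k=-f$, and by parity we may take $h=-(u_{m-1}+u_{m-3}+\cdots)$.

\subsection*{Smoothness}
If $f$ is smooth, then $h$ is smooth in $M^\circ$ because $\der^s$ has injective symbol. For $x$ near $\partial M$, $v$ near the inner normal and a fixed small $t>0$, the function $h(x,v)=h(g_t(x,v))-F_t(x,v)$ is smooth up to the boundary. A homogeneous polynomial in $v$ is determined by its values in finitely many such directions, so $h$ is smooth on $M$.\qed

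\section{Proof of Lemma~\ref{lma:reg}}\label{sec:reg}

Let $u$ be a measurable solution and put $w=e^{iu}$. After two preparatory subsections we show that $w$ has locally bounded variation, that its derivative has no singular part, and that the derivative is bounded. This section does not use Section~\ref{sec:pestov} or Corollary~\ref{cor:ergodic}.

\subsection{Jacobi fields along broken rays}

We will also consider two regular rays joined at an interior \emph{corner}, where the direction changes by a small angle. The frame is carried across the corner by the rotation in the plane of the two directions, and $Q$ is defined as before.

\begin{lemma}\label{lma:coercive}
There is $\eps_0>0$ such that $Q(Y)\geq\eps_0\aabs Y_{H^1}^2$ for every regular ray on a compact interval $I$ and every $Y\in H^1_0(I)$. For each $\ell>0$ there is $\eps_\ell>0$ such that the same holds, with constant $\eps_\ell$, for rays with one corner of angle at most $\eps_\ell$ and no reflection within time $\ell$ of the corner.
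\end{lemma}

\begin{proof}
Since $Q(Y)\geq\aabs{\dot Y}_{L^2}^2-C\aabs Y_{L^2}^2$, it suffices to find a positive lower bound for the lowest Dirichlet eigenvalue of $Q$. Suppose that rays $\gamma_j\colon I_j\to M$, with corner angles tending to zero, have lowest eigenvalues $\Lambda_j\leq1/j$. The eigenvalue depends continuously on the interval and is large for short intervals. After shortening the rays we may therefore assume $0\leq\Lambda_j\leq1/j$.

Let $Y_j$ be an eigenfunction, extended by zero to $\R$. We scale it and shift time so that $\max\abs{Y_j}=\abs{Y_j(0)}=1$. By \eqref{eq:ims},
\begin{equation}\label{eq:cutoff}
Q(\chi Y_j)\leq\int(\dot\chi^2+\Lambda_j\chi^2)\,\der t\qquad\text{for }\chi\in C_c^\infty(\R).
\end{equation}
Thus $Y_j$ is bounded in $H^1_{\mathrm{loc}}(\R)$, and the terms $\ip{B_kY_j}{Y_j}$ are bounded. The reflection times are uniformly separated. Along a subsequence, $Y_j\to Y$ locally uniformly and weakly in $H^1_{\mathrm{loc}}$, the intervals converge to a closed interval $I$, and the rays converge together with their reflection times and frames. We have $\abs Y\leq1=\abs{Y(0)}$, and $Y=0$ outside the interior of $I$. We ignore reflections that converge to $\partial I$.

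Suppose that a reflection becomes tangential in the limit, with direction $v$. Boundedness of \eqref{eq:B} gives $\ip Y\nu^2\,\II(v,v)=0$. If $\II(v,v)=0$, we keep it as a tangential reflection. Otherwise $\rho Y=Y$ at that time, and we delete it from the list of reflections; the vector field $Y$ is then still continuous in the resulting frame. The limit is now a broken ray. Lower semicontinuity, $B_k\geq0$ and \eqref{eq:cutoff} give $Q(\chi Y)\leq\int\dot\chi^2$ along it.

On this ray $Q\geq0$ for compactly supported fields in $H^1_0(I)$. Otherwise some compact subinterval would have lowest eigenvalue zero, contrary to (J). Let $Z$ have compact support in the interior of $I$, and let $\chi_L(t)=\chi(t/L)$ with $\chi=1$ near $0$. For large $L$ the Cauchy--Schwarz inequality gives
\[
Q(Y,Z)^2=Q(\chi_LY,Z)^2\leq CL^{-1}Q(Z).
\]
Hence $Y$ is a Jacobi field, which contradicts (J).
\end{proof}

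Fix $\lambda=\sqrt{\eps_0/2}$. The next lemma is a weighted estimate of Combes--Thomas type~\cite{CT}.

\begin{lemma}\label{lma:split}
Let $0<\ell\leq\ell_0$, let $\gamma$ be a regular ray on $[t_-,t_+]$, and let $t_*$ belong to a subinterval $I_*$ of length $\ell$ on which $\gamma$ is unbroken. Every Jacobi field is uniquely a sum $J=J^++J^-$ of Jacobi fields with $J^\pm(t_\pm)=0$, and
\begin{equation}\label{eq:split}
\aabs{J^\pm(t)}\leq C_\ell e^{-\lambda\abs{t-t_*}}\aabs{J(t_*)}\qquad\text{for }\pm(t-t_*)\geq0.
\end{equation}
If $t_*=t_-$ and $J(t_+)=0$, then
\begin{equation}\label{eq:decay}
\aabs{J(t)}\leq C_\ell e^{-\lambda(t-t_-)}\abs{J(t_-)}.
\end{equation}
\end{lemma}

\begin{proof}
Uniqueness follows from (J). Normalize $\aabs{J(t_*)}=1$. Let $\chi$ be a smooth function that increases from $0$ to $1$ inside $I_*$, and put $G=\ddot\chi J+2\dot\chi\dot J$. By Lemma~\ref{lma:coercive} there is $Y\in H^1_0$ with $Q(Y,Z)=-\int\ip GZ$ for all $Z\in H^1_0$. Then
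\[
J^-=\chi J-Y,\qquad J^+=(1-\chi)J+Y.
\]
With $\omega=e^{\lambda\abs{t-t_*}}$, formula \eqref{eq:ims} gives
\[
\eps_0\aabs{\omega Y}_{H^1}^2\leq Q(\omega Y)=-\int\omega^2\ip GY\,\der t+\lambda^2\aabs{\omega Y}_{L^2}^2.
\]
So $\aabs{\omega Y}_{H^1}\leq C_\ell$, and $\abs Y\leq C_\ell/\omega$. The equation $\ddot Y+\curv Y=G$ gives the same bound for $\dot Y$ on each geodesic piece of length at least $\ell$.

Only the first and last pieces can be shorter, and a short piece is adjacent to a long one. Suppose that the last piece $[t_k,t_+]$ is short. There $Y$ is an ordinary Jacobi field vanishing at $t_+$. For small $\ell_0$, either $Y=0$ on this piece, or $Y(t_k)\neq0$ and
\[
\tfrac12\abs{Y(t_k)}\abs{\dot Y(t_k+)}\leq-\ip{Y(t_k)}{\dot Y(t_k+)}\leq-\ip{Y(t_k)}{\dot Y(t_k-)},
\]
where the last step uses $B_k\geq0$. Hence $\abs{\dot Y(t_k+)}\leq2\abs{\dot Y(t_k-)}$. The first piece is symmetric, and \eqref{eq:split} follows.

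To obtain \eqref{eq:decay}, split the field with Cauchy data $(J(t_-),0)$ at $t_-$. Its component vanishing at $t_+$ is $J$.
\end{proof}

If a Jacobi field along $\gamma_z$ has initial data $\zeta$ and satisfies $\aabs{J(t)}\leq Ae^{-\lambda t}$ on $[0,T]$, then
\begin{equation}\label{eq:dF}
\abs{\der F_T(\zeta)}\leq CA\aabs f_{C^1}.
\end{equation}
Indeed, differentiating the integrand contributes at most $C\aabs f_{C^1}\int\aabs J$. A reflection time moves with speed at most $\abs J/\abs{\ip v\nu}$, and the jump of the integrand there is at most $C\aabs f_{C^1}\abs{\ip v\nu}$. These products are summable because reflections are $\ell_0$ apart.

\subsection{Wave fronts}\label{sec:fronts}

We measure the distance from singular directions by
\[
b(x,v)=\min\{r+(Xr)^2,\ d(x,\Sigma)\},
\]
omitting the second entry if $\Sigma=\emptyset$. This function is Lipschitz, is invariant under $\rho$, and vanishes exactly on $\sing_1\cup\sing_2$. Put $\beta=\lambda/4$ and
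\[
G_\delta=\{z\in SM^\circ:\ b(\phi_tz)\geq\delta e^{-\beta\abs t}\text{ along all of }\gamma_z\}.
\]

\begin{lemma}\label{lma:good}
We have $\mu(SM\setminus G_\delta)\leq C\delta$.
\end{lemma}

\begin{proof}
Let $\chi=\max(2-b/\eps,0)$ with $\eps$ small. The set $\{r+(Xr)^2<2\eps\}$ has measure $O(\eps^{3/2})$, and on it $X(r+(Xr)^2)=O(\eps^{1/2})$. The set $\{d(x,\Sigma)<2\eps\}$ has measure $O(\eps^2)$. Hence $\int(\chi+\abs{X\chi})\,\der\mu\leq C\eps$. For almost every $z$ such that $b(\phi_tz)<\eps$ at some $t\in[k,k+1]$, we have
\[
1\leq\chi(\phi_kz)+\int_k^{\min(k+1,\tau_+(z))}\abs{X\chi}(\phi_tz)\,\der t.
\]
These $z$ therefore form a set of measure at most $C\eps$. Take $\eps=\delta e^{-\beta k}$, sum over $k\geq0$, and reverse time.
\end{proof}

For $0<\ell\leq\ell_0$ let $\free_\ell$ be the open set of vectors whose geodesics stay in $M^\circ$ for $\abs t\leq\ell$. These sets exhaust $SM^\circ$. Fix $\ell$ and $z_0=(x_0,v_0)\in\free_\ell$. Let $H$ be a small disc in $\exp_{x_0}(v_0^\perp)$ with normal coordinates $q$. Unit vectors $v$ over $H$ near $z_0$ have coordinates $(q,p)$, where $p_i=\ip v{\partial_{q_i}}$.

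Let $P\subset\free_\ell$ be a small coordinate ball about $z_0$ in this cross section, and let $P'$ be the concentric ball of half the radius. In the flow box over $P$ we have $\mu=\der q\,\der p\,\der t$. The map from tangent vectors of $P$ to Cauchy data $(J(0),\dot J(0))$ is the identity at $z_0$, so it is as close to the identity as we wish when $P$ is small. Until the end of Section~\ref{sec:bv}, the constants $c$ and $C$ may depend on $\ell$ and $f$, but not on $z_0$, $P$ or $\delta$. How small $\delta$ must be may depend on $P$.

Consider the pairs $(z,T)$ with $z\in P$, $\ell/2<T<\tau_+(z)$ and $y:=\gamma_z(T)\in M^\circ$. By (J),
\[
D(z,T):=\Bigl\lvert\det\frac{\partial y}{\partial(p,T)}\Bigr\rvert\neq0,
\]
so $(q,y)$ are local coordinates on this set. We call the level sets of $y$ \emph{forward fronts}. On a front, $p$ and $T$ are locally functions of $q$. Backward fronts are defined in the same way using $\gamma_z(-T)$, and all statements below have a backward version.

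\begin{lemma}\label{lma:front}
Let $\delta$ be small, $z\in G_\delta\cap P'$ and $T\geq\ell$. The forward front through $(z,T)$ contains a smooth graph over the ball $\abs{q-q(z)}\leq c\delta$, with slope at most $C$. Every $(\tilde z,\tilde T)$ on this graph satisfies
\begin{enumerate}
\item[(a)] $b(\phi_{\tilde T}\tilde z)\geq\frac12\delta e^{-\beta T}$ and $d(\phi_{\tilde T}\tilde z,\phi_Tz)\leq C\delta e^{-\lambda T}$;
\item[(b)] $\abs{F_{\tilde T}(\tilde z)-F_T(z)}\leq C\delta$;
\item[(c)] $D(\tilde z,\tilde T)\leq C_\delta D(z,T)$, where $C_\delta$ is independent of $z$ and $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\abs a\leq c\delta$, and lift the segment $q(z)+sa$, $0\leq s\leq1$, to the front for as long as possible. Parametrize the corresponding rays $\gamma_s$ so that $\gamma_s(T)=y$. The variation field $J$ vanishes at $T$ and is therefore normal. At the time $t_0(s)$ when $\gamma_s$ crosses $H$, it equals the normal component of $a$, and $\abs{t_0'(s)}\leq C\abs a$. By \eqref{eq:decay},
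\begin{equation}\label{eq:slide}
\aabs{J(t)}\leq C\abs ae^{-\lambda t}\qquad\text{for }\min(0,t_0)\leq t\leq T.
\end{equation}
In particular the slope is bounded and the lift stays in a compact part of $P$.

Since $b$ is Lipschitz and invariant under $\rho$, the function $s\mapsto b(\dot\gamma_s(t))$ has Lipschitz constant at most $C\abs ae^{-\lambda t}$. For small $c$ this gives
\begin{equation}\label{eq:clear}
b(\dot\gamma_s(t))\geq\tfrac12\delta e^{-\beta t}\qquad\text{for }0\leq t\leq T.
\end{equation}
A limit of rays satisfying \eqref{eq:clear} is regular, so the lift continues up to $s=1$. It depends smoothly on $a$. Now (a) follows from \eqref{eq:slide} and \eqref{eq:clear}, and (b) follows from \eqref{eq:dF} and the bound on $t_0$.

For (c), let $A$ be the matrix $\dot J(t_0)\mapsto J(T)$ on the Jacobi fields along $\gamma_s$ with $J(t_0)=0$. Then $D$ is comparable to $\abs{\det A}$, so it suffices to bound $\partial_s\log\abs{\det A}$ at each $s$. Choose times $t_0<t_1<\dots<t_N=T$ that are not reflection times, with gaps in $[\ell/8,\ell/2]$. Let $L_k$ be the matrix that propagates Cauchy data from $t_{k-1}$ to $t_k$, written in orthonormal frames that are parallel in $s$. Then $A=\pi L_N\cdots L_1\iota$, where $\iota\eta=(0,\eta)$ and $\pi(\xi,\eta)=\xi$. Cyclicity of the trace gives
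\begin{gather*}
\partial_s\log\abs{\det A}=\sum_{k=1}^N\operatorname{tr}(\Pi_{k-1}L_k^{-1}\partial_sL_k),\\
\Pi_{k-1}=L_{k-1}\cdots L_1\,\iota A^{-1}\pi\,L_N\cdots L_k.
\end{gather*}
The matrix $\Pi_{k-1}$ sends the Cauchy data of a Jacobi field at $t_{k-1}$ to those of its component $J^-$. It is uniformly bounded by Lemma~\ref{lma:split}.

The interval $[t_{k-1},t_k]$ contains at most one reflection. By \eqref{eq:clear} it has $\abs{\ip v\nu}\geq\theta_k$, where $\theta_k^2=\frac12\delta e^{-\beta t_k}$. By the implicit function theorem, the first and second derivatives of the reflection time with respect to the initial vector are $O(\theta_k^{-1})$ and $O(\theta_k^{-3})$. The same bounds then hold for the flow over this interval and for its inverse. With \eqref{eq:slide} we obtain
\[
\bigl\lvert\partial_s\log\abs{\det A}\bigr\rvert\leq C\abs a\sum_k\theta_k^{-4}e^{-\lambda t_k}\leq C\delta^{-1}\sum_ke^{-\lambda t_k/2}\leq C\delta^{-1}.
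\]
This proves (c).
\end{proof}

Forward and backward fronts are uniformly transversal. Let $U^+$ and $U^-$ be the slopes $\partial p/\partial q$ of a forward and a backward front at two points of $P$ with the same $q$. If $P$ is small enough, then
\begin{equation}\label{eq:transversal}
\ip{(U^--U^+)\eta}{\eta}\geq c\abs\eta^2.
\end{equation}
To see this, join the two rays at $q$, which creates a small corner. Let $Y$ equal $\eta$ at the corner, vanish at both ends, and be a Jacobi field on either side. Integration by parts and Lemma~\ref{lma:coercive} give
\[
\ip{\dot Y(0-)-\dot Y(0+)}{\eta}=Q(Y)\geq\eps_\ell\abs\eta^2.
\]
By \eqref{eq:decay} we have $\abs{\dot Y(0\pm)}\leq C\abs\eta$. Hence $\dot Y(0\pm)=U^\pm\eta+o(1)\abs\eta$ uniformly as $P$ shrinks, and \eqref{eq:transversal} follows.

\subsection{Bounded variation}\label{sec:bv}

The following is a quantitative form of Hopf's argument.

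\begin{lemma}\label{lma:hopf}
There is $c_1=c_1(\ell)>0$ such that, for small $\delta$, almost every pair $z,z'\in G_\delta\cap P'$ with $\abs{z-z'}\leq c_1\delta$ satisfies $\abs{u(z)-u(z')}\leq C\delta$.
\end{lemma}

Note that by \eqref{eq:cocycle} the restriction of $u$ to $P\cap\Omega$ is measurable, and that this set has full measure in $P$.

\begin{proof}
\emph{Step 1: the fronts meet.}
Let $p^+(q)$ and $p^-(q)$ describe the forward front through $(z,T)$ and the backward front through $(z',T')$, where $T,T'\geq\ell$. Both are defined on the ball of radius $c\delta/2$ about $q(z)$, and $\abs{p^--p^+}\leq Cc_1\delta$ at its centre. By \eqref{eq:transversal}, if $c_1$ is small, the vector field $p^--p^+$ points outward on the boundary of the ball. It therefore has a zero, which is unique by \eqref{eq:transversal}. We obtain $\tilde z\in P$ and times $\tilde T,\tilde T'$ such that $(\tilde z,\tilde T)$ lies on the first front and $(\tilde z,\tilde T')$ on the second.

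\emph{Step 2: a Jacobian bound.}
Put $a=q(z)-q(\tilde z)$ and $a'=q(z')-q(\tilde z)$. Following the two fronts back along straight segments recovers the original data:
\[
(z,T,z',T')=\Theta(\tilde z,\tilde T,\tilde T',a,a').
\]
The map $\Theta$ is smooth on the open set where these lifts exist. Let $y$ and $y'$ be the far endpoints, and let $D^\pm$ be the forward and backward Jacobians. The map $(\tilde z,\tilde T,\tilde T')\mapsto(y,y')$ has Jacobian $D^+D^-\abs{\det(U^--U^+)}$. Using $(q(z),y,q(z'),y')$ as coordinates on the target, we find
\begin{equation}\label{eq:Theta}
\abs{\det\der\Theta}=\frac{D^+(\tilde z,\tilde T)\,D^-(\tilde z,\tilde T')}{D^+(z,T)\,D^-(z',T')}\,\abs{\det(U^--U^+)}\leq C_\delta'
\end{equation}
at all points that arise from Step 1. By Lemma~\ref{lma:front}(c) the bound is independent of $T$ and $T'$.

\emph{Step 3: rays that exit.}
Suppose that $z\in\Omega$ and $\tau_+(z)<\infty$. The forward end is an exit, because $z\in G_\delta$. As $T\uparrow\tau_+(z)$, the point $y$ tends to a point of $E$. By Lemma~\ref{lma:front}(a) the quantity $\abs{Xr(\phi_{\tilde T}\tilde z)}$ is then bounded below on the whole graph, and by connectedness $Xr$ is negative there. So all these rays exit within time $O(\tau_+(z)-T)$ after passing $y$. For all $T$ close enough to $\tau_+(z)$ we therefore have
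\begin{equation}\label{eq:far}
\abs{u(\phi_{\tilde T}\tilde z)-u(\phi_Tz)}\leq\delta
\end{equation}
at every point of the graph with $\tilde z\in\Omega$.

\emph{Step 4: conclusion.}
Let $C_0$ be the constant in Lemma~\ref{lma:front}(b). Suppose that $\abs{u(z)-u(z')}>(2C_0+2)\delta$ on a set $\mathcal B\subset\Omega\times\Omega$ of admissible pairs that has positive measure. After passing to a subset of positive measure, we may assume one of two things. Either there is a fixed open interval $I^+\subset(\ell,\infty)$ such that Step 3 applies for all $(z,z')\in\mathcal B$ and $T\in I^+$, or $\tau_+(z)=\infty$ throughout $\mathcal B$. In the second case put $I^+=(j,j+1)$, with $j$ to be chosen. Define $I^-$ in the same way from the backward rays of $z'$. The measure $m_0>0$ of $\mathcal B\times I^+\times I^-$ does not depend on $j$.

By Lusin's theorem, for each $\eps>0$ there is a compact set $K\subset\Omega$ with $\mu(SM\setminus K)<\eps$ on which $u$ is continuous. We discard from $\mathcal B\times I^+\times I^-$ the points for which $T$ or $-T'$ is a reflection time or $\tilde z\notin\Omega$. These form a null set, since $\Theta$ is smooth. If $I^+=(j,j+1)$, we also discard the points with $\phi_Tz\notin K$ or $\phi_{\tilde T}\tilde z\notin K$. We do the same for $I^-$.

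By invariance of $\mu$, the set $\{(\zeta,t)\in P\times(j-1,j+2):\phi_t\zeta\in SM\setminus K\}$ has measure $O(\eps)$, uniformly in $j$. By \eqref{eq:Theta} and the area formula, the discarded set has measure $O(\eps)$, again uniformly in $j$. Fix $\eps$ so that this measure is less than $m_0$.

For large $j$, Lemma~\ref{lma:front}(a) and uniform continuity on $K$ show that every remaining point satisfies \eqref{eq:far} and its backward version. For such a point, \eqref{eq:cocycle} and Lemma~\ref{lma:front}(b) show that $u(z)$ and $u(z')$ are both within $(C_0+1)\delta$ of $u(\tilde z)$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lma:bv}
For each $\ell$, the distributional derivative of $w=e^{iu}$ is a finite measure on $\free_\ell$.
\end{lemma}

\begin{proof}
Cover a compact set $K\subset\free_\ell$ by finitely many thin flow boxes over cross sections $P'$. The projection of a box to its cross section maps $G_\delta$ into $G_{\delta/2}$ and changes $u$ by a uniformly Lipschitz function. For small $\delta$, Lemma~\ref{lma:hopf} thus gives $\abs{w(z)-w(z')}\leq C\delta$ for almost all $z\in K\cap G_\delta$ and $z'\in G_\delta$ with $d(z,z')\leq c\delta$. For the other pairs we use $\abs w=1$ and Lemma~\ref{lma:good}. Since $\dim SM=2n-1$,
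\[
\int_K\int_{d(z,z')\leq c\delta}\abs{w(z)-w(z')}\,\der\mu(z')\,\der\mu(z)\leq C\delta^{2n}.
\]
The mollifications $w_\delta$ of $w$ at scale $c\delta$ therefore satisfy $\int_K\abs{\der w_\delta}\,\der\mu\leq C$ for small $\delta$. The constant is independent of $K$, and the claim follows.
\end{proof}

\subsection{Absence of a singular part}

Write the derivative of $w$ on $SM^\circ$ as $Dw=\alpha\,\mu+\xi\,\sigma$. Here $\alpha$ and $\xi$ are complex covector fields, $\abs\xi=1$, and $\sigma\geq0$ is singular with respect to $\mu$. We use two facts about a function of bounded variation in dimension $N$ \cite[Lemma 3.76 and Theorem 3.77]{AFP}. Its derivative vanishes on sets of zero $(N-1)$-dimensional Hausdorff measure, and the restriction of its derivative to a $C^1$ hypersurface is conormal to that hypersurface.

\begin{lemma}\label{lma:singular}
We have $\sigma=0$.
\end{lemma}

\begin{proof}
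Since $Xw=-ifw$ is bounded, $\xi(X)=0$ holds $\sigma$-almost everywhere. Put $\xi_t(z)=\xi(z)\circ(\der\phi_t)^{-1}$, a covector at $\phi_tz$. The Wronskian of two Jacobi fields is constant, because $\curv$ and $B_k$ are symmetric. So there is a nonzero complex Jacobi field $J_z$ along $\gamma_z$ such that, on Cauchy data $(\eta,\eta')$,
\[
\xi_t(z)(\eta,\eta')=\ip{J_z(t)}{\eta'}-\ip{\dot J_z(t)}{\eta}.
\]

By \eqref{eq:cocycle} we have
\begin{equation}\label{eq:w}
w=e^{iF_t}\,(w\circ\phi_t)
\end{equation}
almost everywhere on the open set where $\phi_t$ is a diffeomorphism, and $F_t$ is $C^1$ there. Compare the singular parts of the derivatives of the two sides. For each $t$ we find that $\xi(\phi_tz)$ is proportional to $\xi_t(z)$ for $\sigma$-almost every $z$, and that for Borel subsets $A$ of this open set
\begin{equation}\label{eq:sigma}
\sigma(\phi_tA)=\int_A\abs{\xi_t(z)}\,\der\sigma(z).
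\end{equation}
We now examine the three possible forward ends of $\gamma_z$.

\emph{An exit.} Near such a $z$ the function $u$ agrees almost everywhere with the $C^1$ function $F_{\tau_+}$. These $z$ form a $\sigma$-null set.

\emph{An infinite end.} Take $\ell=\ell_0/4$. By \eqref{eq:sigma} and Lemma~\ref{lma:bv},
\[
\int_{\{\tau_+=\infty\}}\frac1T\int_0^T1_{\free_\ell}(\phi_tz)\abs{\xi_t(z)}\,\der t\,\der\sigma(z)\leq\sigma(\free_\ell)<\infty.
\]
Asymptotically, an infinite ray spends at least half of its time in $\free_\ell$. By Fatou's lemma, for $\sigma$-almost every such $z$ there are times $T_j\to\infty$ with $\phi_{T_j}z\in\free_\ell$ and $\sup_j\abs{J_z(T_j)}<\infty$. On $[T_1,T_j]$ write $J_z$ as a sum of two Jacobi fields, each vanishing at one end. Applying \eqref{eq:decay} to both shows that $J_z$ is bounded on $[0,\infty)$.

\emph{A singular end.} The maps $\Psi_i$ in \eqref{eq:Psi} are defined on manifolds of dimension $2n-2$. By the area formula, the image of the set where $\der\Psi_i$ is not injective has zero $(2n-2)$-dimensional measure. The rest of the domain is a countable union of open sets on which $\Psi_i$ is an embedding. By the two facts quoted above, there is a $\sigma$-null set $\mathcal N$ with the following property. Whenever $\Psi_i(\zeta,s)\in SM^\circ\setminus\mathcal N$, the differential $\der\Psi_i$ is injective at $(\zeta,s)$ and $\xi$ annihilates its image.

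By \eqref{eq:sigma}, for $\sigma$-almost every $z$ we have $\phi_tz\notin\mathcal N$, and $\xi(\phi_tz)$ is proportional to $\xi_t(z)$, for all rational $t$ with $\phi_tz\in SM^\circ$. Suppose that $\gamma_z$ ends at $\zeta=(x,v)\in\sing_i$, and choose a rational $t$ in its last geodesic piece. Transporting to the endpoint, we see that $T_\zeta\sing_i+\R X$ is a hyperplane annihilated by $\xi_{\tau_+}(z)$. Its projection to $T_xM$ lies in $T_x\partial M$ if $i=1$, and in $T_x\Sigma+\R v$ if $i=2$. A hyperplane whose projection is not onto contains all vertical vectors $(0,\eta')$. Hence $J_z(\tau_+(z))=0$.

The same arguments apply to the backward end. Thus, for $\sigma$-almost every $z$, the field $J_z$ is bounded and vanishes at the finite ends of $\gamma_z$. Condition (J), applied to its real and imaginary parts, gives $J_z=0$. As $\abs\xi=1$, this forces $\sigma=0$.
\end{proof}

\subsection{Boundedness of first derivatives}

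We now know that $w\in W^{1,1}_{\mathrm{loc}}(SM^\circ)$, and that $\alpha=\der w$ is integrable on each $\free_\ell$. We claim that
\begin{equation}\label{eq:alpha}
\abs\alpha\leq C\aabs f_{C^1}\quad\text{almost everywhere},
\end{equation}
with $C$ independent of $f$ and $u$. Since $\abs{\alpha(X)}=\abs f$, it is enough to consider Cauchy data $\zeta$ of unit length. By \eqref{eq:w}, for almost all $(z,t)$ and all tangent vectors $\zeta'$ at $z$,
\begin{equation}\label{eq:chain}
\abs{\alpha_z(\zeta')}\leq\abs{\alpha_{\phi_tz}}\,\abs{\der\phi_t\zeta'}+\abs{\der F_t(\zeta')}.
\end{equation}

We may assume that $\gamma_z$ has no singular end. If it exits forward, put $t_+=\tau_+(z)$. Otherwise, the argument with Fatou's lemma used above gives, for almost every $z$, a sequence of times $t_+\to\infty$ along which \eqref{eq:chain} holds and $\abs{\alpha_{\phi_{t_+}z}}$ stays bounded. Choose $t_-<0$ in the same way. Split $\zeta=\zeta^++\zeta^-$ into the data of Jacobi fields $J^\pm$ with $J^\pm(t_\pm)=0$.

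Suppose first that the geodesic piece of $\gamma_z$ through $z$ has length at least $\ell_0$. Then \eqref{eq:split} holds with $t_*=0$ and $\ell=\ell_0$. In the case of an exit, $u=F_{\tau_+}$ near $z$, and $\der\tau_+(\zeta^+)=0$ because $J^+(\tau_+)=0$. So \eqref{eq:dF} gives $\abs{\alpha_z(\zeta^+)}\leq C\aabs f_{C^1}$. In the case of an infinite end, \eqref{eq:chain} gives the same bound with an additional term $O(e^{-\lambda t_+})$. The vector $\zeta^-$ is treated in the same way. Adding the two bounds and passing to the limit gives $\abs{\alpha_z(\zeta)}\leq C\aabs f_{C^1}$.

If the piece has length $L<\ell_0$, then it is a chord with both ends on $E$. For small $\ell_0$ we have $\aabs{J^\pm}\leq C/L$ on it. Integration over a time at most $L$ gives the same bound. This proves \eqref{eq:alpha}.

Finally, apply \eqref{eq:alpha} to $u/j$, which is a measurable solution for $f/j$. The functions $-ij(e^{iu/j}-1)$ have representatives with Lipschitz constant at most $C\aabs f_{C^1}$, and they converge to $u$ almost everywhere. Hence $u$ has such a representative on $SM$. Along almost every ray it satisfies \eqref{eq:cocycle}, so it is continuous across reflections, and it vanishes at exits. The boundary conditions therefore hold almost everywhere on $\partial(SM)$, and by continuity everywhere. This proves Lemma~\ref{lma:reg}.\qed

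\section{Applications to periodic broken rays}\label{sec:appl}

When the whole boundary reflects, the natural data are the integrals over periodic rays; see \cite[Section 6]{IS}. For manifolds without boundary the following theorem corresponds to results of \cite{GK,CS,DS}.

\begin{theorem}\label{thm:periodic}
Assume \textup{(C)}, \textup{(J)} and $E=\emptyset$. Let $f$ be a $C^1$ symmetric tensor field of order $m$, and if $m\geq2$ assume that the sectional curvature is nonpositive. If $f$ integrates to zero over every regular periodic broken ray, then $f=\der^sh$ for a Lipschitz tensor field $h$ with $h\circ\rho=h$ over $\partial M$. If $f$ is smooth, so is $h$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lma:reg} and~\ref{lma:pestov} it suffices to find a measurable solution. We adapt the closing argument of Liv\v sic~\cite{Livsic}. Take a cross section $P$ as in Section~\ref{sec:fronts}. For small $\delta$ the set $G_\delta\cap P'$ has positive measure. Choose a compact subset $A$ of positive measure whose diameter is a small multiple of $\delta$. We claim that
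\begin{equation}\label{eq:returns}
\sup\{\abs{F_T(z)}:\ z\in A,\ \phi_Tz\in A\}<\infty.
\end{equation}

We may assume that $T$ is large and positive. On $[0,T]$ we have
\[
b(\phi_tz)\geq\delta\max(e^{-\beta t},e^{-\beta(T-t)}).
\]
By (J), nearby rays are parametrized by their endpoints $(q,q')\in H\times H$. Move both endpoints along segments of length at most $c\delta$, and shift time so that the variation field is normal. By \eqref{eq:decay} it satisfies $\aabs{J(t)}\leq Cc\delta(e^{-\lambda t}+e^{-\lambda(T-t)})$. The continuation argument in Lemma~\ref{lma:front} thus gives a smooth family of regular rays $\gamma_{q,q'}$, and the integral of $f$ over each of them is within $C\delta$ of $F_T(z)$.

Let $p^+(q)$ and $p^-(q)$ be the $p$-coordinates of the initial and final velocities of $\gamma_{q,q}$. By \eqref{eq:decay}, the derivative of $p^--p^+$ is $U^--U^++O(e^{-\lambda T})$. For large $T$ it satisfies \eqref{eq:transversal} with half the constant. Moreover $\abs{p^--p^+}\leq C\operatorname{diam}A$ at $q(z)$. As in Step 1 of Lemma~\ref{lma:hopf}, $p^--p^+$ has a zero. The corresponding ray is periodic, so $\abs{F_T(z)}\leq C\delta$. This proves \eqref{eq:returns}.

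By Corollary~\ref{cor:ergodic} almost every orbit meets $A$. On such orbits put
\[
u(z)=\sup\{F_t(z):\ t\in\R,\ \phi_tz\in A\}.
\]
This function is measurable, is finite by \eqref{eq:returns}, and satisfies \eqref{eq:cocycle}.
\end{proof}

\subsection{Length spectrum of Sinai billiards}
Let $M$ be a flat torus $\mathbb T^n$, $n\geq2$, from which finitely many smooth strictly convex bodies with disjoint closures have been removed, and let $R=\partial M$. Assume that the horizon is finite, in the sense that $M$ contains no complete straight line. Then (J) holds by Proposition~\ref{prop:examples}(c). In particular a regular periodic ray has no nonzero periodic Jacobi field, so it persists smoothly under small deformations of the obstacles.

For $n=2$, Finamore and Leguil~\cite{FL} showed that such a table is determined by an enriched marked length spectrum, which also includes closed curves that slide along the obstacles. The next statement is only infinitesimal, but it holds in every dimension and uses only true billiard orbits.

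\begin{corollary}
Let $\psi_s$ be a smooth family of diffeomorphisms of $\mathbb T^n$ with $\psi_0=\mathrm{id}$, and put $V=\partial_s\psi_s|_{s=0}$. Suppose that the length of every regular periodic ray of $M$, continued to the tables $\psi_s(M)$, has zero derivative at $s=0$. Then there is a constant vector $V_0$ with $\ip V\nu=\ip{V_0}\nu$ on $\partial M$. That is, to first order the obstacles move by a common translation.
\end{corollary}

\begin{proof}
Consider the metrics $\psi_s^*g$ on $M$, whose derivative at $s=0$ is $2\,\der^sV$. A periodic broken ray is a critical point of length among closed curves with vertices on $\partial M$. The derivative of its length is therefore the integral of $\der^sV$ over it. Theorem~\ref{thm:periodic} gives a smooth vector field $h$, tangent to $\partial M$, with $\der^s(V-h)=0$. The Killing field $V_0=V-h$ lifts to the complement of the obstacles in $\R^n$, which is connected. The lift is the restriction of an affine vector field and is periodic, so it is constant.
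\end{proof}

\end{document}
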